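\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\rd}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Universality of $\beta$-Ensembles by Comparison of Gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Bourgade, Erd\H os and Yau that, for every $\beta>0$, the bulk gap statistics of a log-gas with a uniformly convex potential agree with the Gaussian ones. The particles need to be located only to precision $o(1)$. The proof applies to $C^4$ potentials and to individual gaps.
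\end{abstract}

\section{Introduction}

Wigner predicted that the spacings between the energy levels of a large system retain no information about the system other than its symmetry. For invariant matrix ensembles this is a question about the Gibbs measure
\begin{equation}\label{mu}
\mu_V^{(N)}(\rd\la)=\frac1{Z}\,e^{-H(\la)}\rd\la,\qquad
H(\la)=\frac{\beta N}{2}\sum_{k=1}^N V(\la_k)-\beta\sum_{k<l}\log(\la_l-\la_k),
\end{equation}
on $\Xi^{(N)}=\{\la_1<\dots<\la_N\}$. One has to show that the rescaled gaps in the bulk depend asymptotically on $\beta$ alone. For $\beta=1,2,4$ this was done with orthogonal polynomials; see \cite{DG,PS}. For general $\beta$ the Gaussian case has a tridiagonal model \cite{DE}, from which Valk\'o and Vir\'ag \cite{VV} obtained its bulk limit.

Universality for all $\beta>0$ was first proved by Bourgade, Erd\H os and Yau \cite{BEY}, for convex analytic $V$ and for averages over $N^k$ consecutive gaps. They locate the particles to precision $N^{-1+\e}$ by a multiscale argument, and then compare conditional measures through Dirichlet forms. This approach was extended in \cite{BEY2,BEY3,EY}.

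Shorter proofs were found by Shcherbina \cite{Sh} and by Bekerman, Figalli and Guionnet \cite{BFG}. Both transport one equilibrium measure onto another, with regularity up to the edges, and both rely on sharp fluctuation estimates for linear statistics, derived from loop equations. The first uses \cite{VV} to pass from one bulk energy to another. The second compares gaps carrying the same index. More recent proofs characterize the limiting point process, by loop equations \cite{BH,HP} or by DLR equations \cite{CL} (see also \cite{As}). Their input is a local law valid down to the microscopic scale.

The proof in this paper uses no rigidity estimate, local law, fluctuation estimate, dynamics or matrix model. Its only asymptotic input is the classical large deviation bound which says that every particle is within $o(1)$ of its classical location. There are two steps.

\medskip\noindent
{\it Step 1. A more convex potential produces smaller gaps.} Suppose that the external potential of one log-gas is more convex than that of another, gap by gap. Then the two can be coupled so that all gaps of the first are at most those of the second (Proposition \ref{prop:comp}). The conclusion is microscopic. The hypothesis is an inequality between quantities of order $N$, which a law of large numbers can verify once a factor $1+\e$ is given up.

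\medskip\noindent
{\it Step 2. A block of one ensemble is dominated by the whole of another.} Take a positive fraction of consecutive particles in one ensemble, and change variables so that their profile is close to that of a second, smaller ensemble. The particles outside the block compress it. By Step 1, the normalized gaps of the block are asymptotically at most those of the second ensemble. Applying this in both directions shows that every normalized bulk gap has mean $1+o(1)$. Ordered random variables with equal means coincide, and universality follows.

\medskip
Several ingredients come from earlier work. The monotonicity behind Step 1 was discovered by Tsai \cite{Ts} for the gaps of Dyson Brownian motion with $\beta\ge1$; related gap couplings appear in \cite{AH,AL}. We express it through the linear operator used in \cite{BEYY} to couple two Dyson Brownian motions. In place of the dynamics we use an optimal coupling, so that $\beta<1$ needs no separate treatment. This is a static form of the duality argument of Natile, Peletier and Savar\'e \cite{NPS}, close to the proofs of the five gradients inequality \cite{DMSV,DMR}. The resulting statement resembles Caffarelli's contraction theorem \cite{Ca}. Optimal transport was applied to uniqueness for log-gases in \cite{EHL}. In Step 2, the idea of viewing a block in the field of the other particles is from \cite{BEY}, and the change of variables is a local version of the one in \cite{Sh,BFG}. What we add is the comparison inequality of Step 1 and its use to deduce universality from macroscopic information.

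\section{Statement of the main result}

Fix $\beta>0$. We call $V$ {\it admissible} if $V\in C^4(\R)$ and $\inf_\R V''>0$. The equilibrium measure of such a potential has a density $\rho=\rho_V$, supported on an interval $[A,B]$. Let $F_V$ be its distribution function and $Q_V:[0,1]\to[A,B]$ the inverse of $F_V$. We write $\E_\mu$ for the expectation under $\mu=\mu_V^{(N)}$. In the Gaussian case $V(x)=x^2/2$ we write $\E_{\rm Gauss}$, and the density is $\rho_{sc}(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$. Set $\llbracket x,y\rrbracket=\mathbb Z\cap[x,y]$.

\begin{theorem}\label{thm:main}
Let $V$ be admissible, $E\in(A,B)$ and $E'\in(-2,2)$. Put $L=\lfloor N\int_A^E\rho\rfloor$ and $L'=\lfloor N\int_{-2}^{E'}\rho_{sc}\rfloor$, and let $K=K_N$ be positive integers with $K=o(N)$. For every Lipschitz function $G:\R\to\R$,
\[
\lim_{N\to\infty}\Bigg|\E_\mu\frac1K\sum_{i=L+1}^{L+K}G\big(N\rho(E)(\la_i-\la_{i+1})\big)
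-\E_{\rm Gauss}\frac1K\sum_{i=L'+1}^{L'+K}G\big(N\rho_{sc}(E')(\la_i-\la_{i+1})\big)\Bigg|=0.
\]
\end{theorem}

Theorem 2.1 of \cite{BEY} is the case of analytic $V$, smooth compactly supported $G$, and $K=N^k$ with $0<k\le\frac12$.

\medskip\noindent
{\it Remark.} In the preprint of \cite{BEY} the densities are printed in the denominator, both inside $G$ and in front of the sums, and the Gaussian potential is printed as $x^2$. We have corrected these normalizations. With the printed ones, replacing $V(x)$ by $V(cx)$ and $E$ by $E/c$, for large $c$, would make the first term arbitrarily small without changing the second. The proof in \cite{BEY} compares ensembles with equal local densities, and in that case the two formulations are equivalent.

\medskip
The averaging plays no role in our argument. Define the classical locations and the normalized gaps of $\mu_V^{(N)}$ by
\[
\gamma_k=Q_V(k/N),\qquad s_k=N\rho_V(\gamma_k)(\la_{k+1}-\la_k).
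\]
Each ensemble is always normalized with its own density and its own number of particles.

\begin{theorem}\label{thm:single}
Let $V$ be admissible, $0<\alpha<\frac12$, $r\ge1$, and let $G:\R^r\to\R$ be Lipschitz. As $N\to\infty$, uniformly in $i,i'\in\llbracket\alpha N,(1-\alpha)N\rrbracket$, we have $\E_\mu s_i\to1$ and
\[
\E_\mu G(s_i,\dots,s_{i+r-1})-\E_{\rm Gauss}G(s_{i'},\dots,s_{i'+r-1})\to0 .
\]
\end{theorem}

This also covers the joint gap statistics in the remark after \cite[Theorem 2.1]{BEY}. Universality of individual gaps was proved for $\beta\ge1$ in \cite{EY,BEY3}, and for all $\beta>0$, with $i=i'$ and smoother $V$, in \cite{BFG}. We do not reprove the rigidity theorem of \cite{BEY} or its corollary on correlation functions.

Section \ref{sec:macro} collects the macroscopic estimates. Section \ref{sec:local} states the comparison principle, carries out Step 2, and ends with the proofs of both theorems. The comparison principle is proved in Section \ref{sec:comp}, independently of the other results. Constants $C,c>0$ do not depend on $N$.

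\section{Macroscopic accuracy for particle locations}\label{sec:macro}

We use three classical facts about an admissible potential. For (a) and (b), see \cite[Chapters I and IV]{ST} or \cite[Chapter 11]{PS}.

\begin{itemize}
\item[(a)] On its support $[A,B]$, the equilibrium density is
\[
\rho(t)=\frac{\sqrt{(t-A)(B-t)}}{2\pi^2}\int_A^B\frac{V'(t)-V'(y)}{t-y}\,\frac{\rd y}{\sqrt{(y-A)(B-y)}}.
\]
We need only the consequence that $\rho$ is positive and $C^2$ on $(A,B)$. Thus $Q_V$ is continuous on $[0,1]$ and is a $C^3$ diffeomorphism from $(0,1)$ to $(A,B)$.

\item[(b)] The function $\frac12V(t)-\int\log|t-y|\,\rho(y)\rd y$ is constant on $[A,B]$ and strictly larger elsewhere.

\item[(c)] For every $\eta>0$ there are $C,c>0$ such that $\P_\mu(\max_k|\la_k-\gamma_k|>\eta)\le Ce^{-cN}$.
\end{itemize}

Fact (c) combines two large deviation bounds. For fixed $\eta'>0$, outside an event of exponentially small probability, the empirical distribution function is uniformly within $\eta'$ of $F_V$ (\cite{BAG}, \cite[Theorem 2.6.1]{AGZ}), and all particles lie in $[A-\eta',B+\eta']$ (\cite[Proposition 2.1]{BG}, whose hypothesis is (b)). Since $Q_V$ is uniformly continuous, (c) follows.

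The density of $\mu$, extended by zero, belongs to $W^{1,1}(\R^N)$. Indeed, it is continuous on $\R^N$ and $C^1$ in $\Xi^{(N)}$. Its gradient is integrable because $|t|^{\beta-1}$ is locally integrable, $|V'|e^{-cV}$ is integrable, and $e^{-cV}$ decays faster than any power. So for every $\beta>0$ we can integrate by parts without boundary terms.

The first lemma controls all errors coming from atypical configurations.

\begin{lemma}\label{lem:bad}
There is a sequence $\eta_N\to0$ such that, with
\[
\Omega=\Big\{\max_k|\la_k-\gamma_k|\le\eta_N\Big\},\qquad
\Lambda={\bf 1}_{\Omega^c}\sum_{k=1}^N\big(1+|\la_k|+|V'(\la_k)|\big),
\]
we have $\E_\mu\Lambda\le CN^{-2}$.
\end{lemma}

\begin{proof}
By (c), we have $\P_\mu(\Omega^c)\le CN^{-3}$ if $\eta_N\le1$ tends to zero slowly enough. Take $M$ such that $[A-1,B+1]\subset[-M,M]$ and $tV'(t)>0$ for $|t|\ge M$. Let $\chi$ be smooth, odd and nondecreasing, with $\chi=0$ on $[0,M]$ and $\chi=1$ on $[M+1,\infty)$. Integration by parts gives
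\[
\frac{\beta N}2\,\E_\mu\sum_k(\chi V')(\la_k)
=\E_\mu\Big[\sum_k\chi'(\la_k)+\beta\sum_{k<l}\frac{\chi(\la_k)-\chi(\la_l)}{\la_k-\la_l}\Big]
\le CN^2\,\P_\mu(\Omega^c),
\]
since the bracket vanishes on $\Omega$. Moreover $\chi V'\ge0$, and $1+|t|+|V'(t)|\le C(1+(\chi V')(t))$ by uniform convexity. Hence $\E_\mu\Lambda\le CN\,\P_\mu(\Omega^c)$.
\end{proof}

\begin{lemma}\label{lem:mean}
There are indices $k_\pm(N)\in\llbracket N/4,3N/4\rrbracket$ with $\E_\mu s_{k_-}\le1+o(1)$ and $\E_\mu s_{k_+}\ge1-o(1)$.
\end{lemma}

\begin{proof}
Put $w_k=(N\rho(\gamma_k))^{-1}=N^{-1}Q_V'(k/N)$ and sum over $k\in\llbracket N/4,3N/4\rrbracket$. The Riemann sum $\sum w_k$ tends to $Q_V(3/4)-Q_V(1/4)$. The sum $\sum w_k\E_\mu s_k=\sum\E_\mu(\la_{k+1}-\la_k)$ telescopes, and by Lemma \ref{lem:bad} it has the same limit. So a weighted average of the numbers $\E_\mu s_k$ tends to $1$.
\end{proof}

\section{The local measure}\label{sec:local}

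\subsection{Log-gases in a random field}

For $x\in\R^n$ write $Dx\in\R^{n-1}$ for the vector of gaps, $Dx_k=x_{k+1}-x_k$. On $\Xi^{(n)}$ let
\[
H_0(x)=-\beta\sum_{k<l}\log(x_l-x_k).
\]

\begin{definition}\label{def:gas}
Let $X\in\Xi^{(n)}$ and $a\in\R^n$ be random vectors such that $|X|$, $|a|$ and all $1/DX_k$ are integrable. We call $X$ a log-gas in the field $a$ if it has a density $p\in W^{1,1}(\R^n)$ and, almost surely,
\begin{equation}\label{score}
-\frac{\nabla p}{p}(X)=\nabla H_0(X)+\E[a\mid X].
\end{equation}
\end{definition}

For example, \eqref{mu} is a log-gas in the field $a_k=\frac{\beta N}2V'(\la_k)$. The ratio $Da_k/DX_k$ measures the convexity of the external potential across the $k$-th gap. The following comparison principle is proved in Section \ref{sec:comp}.

\begin{proposition}\label{prop:comp}
Let $X,Y\in\Xi^{(n)}$ be log-gases in the fields $a,b$, and let $\kappa_1,\dots,\kappa_{n-1}$ be positive numbers. There is a coupling of $X$ and $Y$ such that
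\begin{equation}\label{comp}
\sum_k\kappa_k\,\E(DX_k-DY_k)_+\le\sum_k\E(\kappa_kDX_k-Da_k)_++\sum_k\E(Db_k-\kappa_kDY_k)_+ .
\end{equation}
\end{proposition}

We apply it to two ensembles of different sizes. Let $V,W$ be admissible, let $\la$ have law $\mu_V^{(N)}$, and let $\wt\la$ have law $\mu_W^{(n)}$. Quantities attached to the second ensemble carry a tilde.

\begin{proposition}\label{prop:block}
Consider a sequence of integers $(N,n,i,h)$ along which $N\to\infty$ and
\[
\frac iN\to u,\qquad\frac hn\to v\in(0,1),\qquad\frac nN\to m,\qquad 0<m<\min(u,1-u).
\]
For every $\e\in(0,1)$ there are couplings of $\la$ and $\wt\la$ such that, for each fixed integer $d\ge0$,
\[
\E\big(s_{i+d}-(1+\e)^2\,\wt s_{h+d}\big)_+\to0 .
\]
\end{proposition}

The proof occupies the next two subsections. In it, $\e$ is fixed and $N$ is large.

\subsection{Matching the density profiles}

Put $j=i-h$ and $I=\llbracket j+1,j+n\rrbracket$. Then $j/N\to q:=u-mv$, and $0<q<q+m<1$. Thus the block $I$ lies in the bulk of the first ensemble. We change variables so that its profile becomes $\rho_W$ with the two edges cut off.

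For small $\delta>0$ set
\[
m_\delta=\frac m{1-4\delta},\qquad J=[Q_W(\delta),Q_W(1-\delta)],\qquad
z(w)=Q_W\big(2\delta+(1-4\delta)w\big),\quad w\in[0,1].
\]
The range of $z$ is a compact subset of the interior of $J$. Define
\[
T(t)=Q_V\big(q+m_\delta(F_W(t)-2\delta)\big),\qquad t\in J.
\]
As $\delta\to0$ we have $m_\delta\to m$, and $z\to Q_W$ uniformly. We can therefore fix $\delta$ so small that the argument of $Q_V$ above stays in $(0,1)$ and
\begin{align}
W''(Q_W(w))&<(1+\e)\,W''(z(w))\quad\text{for all }w\in[0,1],\label{delta1}\\
m_\delta\,\rho_W(z(v))&<(1+\e)\,m\,\rho_W(Q_W(v)).\label{delta2}
\end{align}
By (a), $T$ is $C^3$ on $J$ and $T'>0$. Extend $T$ to a diffeomorphism of $\R$ by extending $\log T'$ to a compactly supported $C^2$ function. Let $\tau$ be the density of the image of $\rho_V$ under $T^{-1}$. By construction,
\begin{equation}\label{tau}
\tau=T'\cdot(\rho_V\circ T),\qquad\tau=m_\delta\rho_W\ \text{ on }J,\qquad T(z(w))=Q_V(q+mw).
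\end{equation}

Let $x_l=T^{-1}(\la_l)$ for $1\le l\le N$. The two log-gases to be compared are
\[
X=(x_{j+1},\dots,x_{j+n}),\qquad Y=(1+\e)\wt\la .
\]
The field of $Y$ is $b_k=\frac{\beta n}{2(1+\e)}W'(\wt\la_k)$. To find the field of $X$, introduce
\[
R(t,y)=\log\frac{T(t)-T(y)}{t-y}=\log\int_0^1T'\big(y+w(t-y)\big)\rd w .
\]
This is a $C^2$ function with bounded gradient, and $\partial_1R(t,t)=\frac12(\log T')'(t)$. The vector $x$ has a $W^{1,1}$ density, with Hamiltonian
\[
H_0(x)+\frac{\beta N}2\sum_lV(T(x_l))-\beta\sum_{k<l}R(x_k,x_l)-\sum_l\log T'(x_l).
\]
So $x$ is a log-gas in the field $(\beta N\Phi'(x_l))_l$, where $\Phi$ is the random function
\[
\Phi(t)=\frac12V(T(t))-\frac1N\sum_{l=1}^NR(t,x_l)+\frac1N\Big(\frac12-\frac1\beta\Big)\log T'(t).
\]
Integrating out the variables $x_l$, $l\notin I$, commutes with weak differentiation in the remaining ones. Hence $X$ is a log-gas in the field
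\begin{equation}\label{field}
a_k=\beta N\Phi'(X_k)-\beta\sum_{l\notin I}\frac1{X_k-x_l}.
\end{equation}

\subsection{Convexity of the external potential}

We estimate the right side of \eqref{comp} for
\[
\kappa_k=\frac{\beta n}{2(1+\e)}\,W''(Q_W(k/n)),\qquad\text{so that}\quad cN\le\kappa_k\le CN .
\]
On $\wt\Omega$, the mean value theorem gives, uniformly in $k$,
\begin{equation}\label{upper}
\frac{Db_k}{DY_k}=\frac{\beta n}{2(1+\e)^2}\big[W''(Q_W(k/n))+o(1)\big]\le\kappa_k .
\end{equation}

For $X$ we need the opposite inequality. If $l\notin I$, the function $t\mapsto-1/(t-x_l)$ is increasing on $[X_1,X_n]$. Therefore {\it deleting terms from the sum in \eqref{field} can only decrease $Da_k$}. This is why we need no microscopic information on the particles next to the block. We keep only the indices with $\gamma_l\notin T(J)$, all of which lie outside $I$. This gives
\begin{equation}\label{drop}
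Da_k\ge\beta N\big[U_N'(X_{k+1})-U_N'(X_k)\big],\qquad
U_N(t)=\Phi(t)-\frac1N\sum_{l:\,\gamma_l\notin T(J)}\log|t-x_l| .
\end{equation}

On $\Omega$ we have $x_l=T^{-1}(\gamma_l)+o(1)$ and, by \eqref{tau}, $X_k=z(k/n)+o(1)$, uniformly in $l$ and $k$. For $t$ in a compact subset of the interior of $J$, the two sums in $U_N''(t)$ are then Riemann sums without singularities. Hence $U_N''=U''+o(1)$, uniformly on such sets and on $\Omega$, where
\[
U(t)=\frac12V(T(t))-\int R(t,y)\tau(y)\rd y-\int_{J^c}\log|t-y|\,\tau(y)\rd y .
\]
For $t\in J$, we use (b) for $V$, then \eqref{tau} and (b) for $W$, to obtain
\[
U(t)={\rm const}+\int_J\log|t-y|\,\tau(y)\rd y
={\rm const}+m_\delta\Big[\frac12W(t)-\int_{J^c}\log|t-y|\,\rho_W(y)\rd y\Big].
\]
The last integral is concave in $t$, so $U''\ge\frac m2W''$ in the interior of $J$. By \eqref{drop} and \eqref{delta1}, on $\Omega$ and uniformly in $k$,
\begin{equation}\label{lower}
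\frac{Da_k}{DX_k}\ge\frac{\beta n}2\big[W''(z(k/n))-o(1)\big]\ge\kappa_k .
\end{equation}

On $\Omega^c$ we delete the entire sum in \eqref{field} and use $|\Phi'(x_l)|\le C(1+|V'(\la_l)|)$ and $|x_l|\le C(1+|\la_l|)$. On $\wt\Omega^c$ we use $|b_k|\le CN|W'(\wt\la_k)|$. Together with \eqref{lower} and \eqref{upper}, this yields
\[
\sum_k(\kappa_kDX_k-Da_k)_+\le CN\Lambda,\qquad\sum_k(Db_k-\kappa_kDY_k)_+\le CN\wt\Lambda .
\]
By Proposition \ref{prop:comp} and Lemma \ref{lem:bad}, there is a coupling with
\begin{equation}\label{dom}
\sum_k\E(DX_k-DY_k)_+\le CN^{-2}.
\end{equation}
We extend it to a coupling of $\la$ and $\wt\la$ by sampling $(x_l)_{l\notin I}$ from its conditional law given $X$.

It remains to undo the change of variables. Let $k=h+d$, so that $k/n\to v$ and $j+k=i+d$. On $\Omega$, the mean value theorem, \eqref{tau} and \eqref{delta2} give
\[
s_{i+d}=N\big[\tau(z(v))+o(1)\big]DX_k\le(1+\e)\,n\rho_W(\wt\gamma_k)\,DX_k .
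\]
On $\Omega^c$ we have $s_{i+d}\le CN\Lambda$. Since $n\rho_W(\wt\gamma_k)DY_k=(1+\e)\wt s_k$, in both cases
\[
\big(s_{i+d}-(1+\e)^2\,\wt s_{h+d}\big)_+\le CN(DX_k-DY_k)_++CN\Lambda .
\]
The right side has expectation $O(N^{-1})$ by \eqref{dom} and Lemma \ref{lem:bad}. This proves Proposition \ref{prop:block}.\qed

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:single}]
It suffices to consider arbitrary sequences of indices $i=i(N)$ and $i'=i'(N)$ in the given range. By passing to subsequences, we may assume that all ratios of indices to particle numbers used below converge. Let $u=\lim i/N\in(0,1)$.

We first show that $\E_\mu s_i\to1$, by two applications of Proposition \ref{prop:block} with $W=V$. Let $\mu$ be the larger ensemble, and take $n=\lfloor\frac12\min(u,1-u)N\rfloor$ and $h=k_-(n)$. Lemma \ref{lem:mean} gives
\[
\limsup\E_\mu s_i\le(1+\e)^2 .
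\]
Next let $\mu$ be the smaller ensemble, with index $i$. For the larger one take $\mu_V^{(5N)}$ with index $k_+(5N)$, which is allowed because $\frac15<\frac14$. Lemma \ref{lem:mean} now gives
\[
1\le(1+\e)^2\liminf\E_\mu s_i .
\]
Letting $\e\to0$ proves the first assertion, for every admissible potential.

Let $s_k^*$ denote the normalized gaps of the Gaussian ensemble with $4N$ particles. Apply Proposition \ref{prop:block} with this as the larger ensemble, at index $2N$, and with $\mu$ as the smaller one, at index $i$. For $0\le d<r$, the variable $S=s^*_{2N+d}-(1+\e)^2s_{i+d}$ satisfies $\E S_+\to0$. By the first assertion,
\[
\E|S|=2\E S_+-\E S\to(1+\e)^2-1\le3\e .
\]
Hence $\limsup\E|s^*_{2N+d}-s_{i+d}|\le6\e$, under one coupling for all these $d$. Since $G$ is Lipschitz and $\e$ is arbitrary,
\[
\E_\mu G(s_i,\dots,s_{i+r-1})-\E\,G(s^*_{2N},\dots,s^*_{2N+r-1})\to0 .
\]
The second term depends on neither $V$ nor $i$. Subtracting the same statement for the Gaussian potential and the index $i'$ completes the proof.
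\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $K=o(N)$, we have $\rho(E)/\rho(\gamma_i)\to1$ uniformly in $i\in\llbracket L+1,L+K\rrbracket$. As $\E_\mu s_i$ is bounded and $G$ is Lipschitz,
\[
\E_\mu G\big(N\rho(E)(\la_i-\la_{i+1})\big)=\E_\mu G(-s_i)+o(1)
\]
uniformly in these $i$. The same holds for the Gaussian terms. Apply Theorem \ref{thm:single} with $r=1$ and average over the indices.
\end{proof}

\section{Comparison of gaps}\label{sec:comp}

We now prove Proposition \ref{prop:comp}. The coupling is one that minimizes $\E\,{\sf c}(X-Y)$ for the convex Lipschitz cost
\[
{\sf c}(u)=\sum_{k=1}^{n-1}(Du_k)_+,\qquad u\in\R^n .
\]
Say that $\theta\in[0,1]^{n-1}$ is {\it adapted} to $u$ if $\theta_k=1$ whenever $Du_k>0$, and $\theta_k=0$ whenever $Du_k<0$. Let $e^{(k)}\in\R^n$ be the step vector $e^{(k)}_i={\bf 1}_{i>k}$. Every $u\in\R^n$ decomposes as
\begin{equation}\label{steps}
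u=u_1e^{(0)}+\sum_{k=1}^{n-1}Du_k\,e^{(k)} .
\end{equation}

\subsection{The optimal coupling}

\begin{lemma}\label{lem:ot}
Let $p,\wt p\in W^{1,1}(\R^n)$ be probability densities with finite first moments. There are a coupling $(X,Y)$ of $p$ and $\wt p$, and a random vector $\theta$ adapted to $X-Y$, such that
\[
\E\Big[\theta\cdot D\Big(\frac{\nabla p}{p}(X)-\frac{\nabla\wt p}{\wt p}(Y)\Big)\Big]\ge0 .
\]
\end{lemma}

\begin{proof}
The cost is continuous and $0\le{\sf c}(x-y)\le C_n(|x|+|y|)$. Kantorovich duality \cite[Theorem 5.10]{Vi} therefore provides a coupling $(X,Y)$ and functions $\varphi,\psi$ with
\begin{equation}\label{dual}
\varphi(x)-\psi(y)\le{\sf c}(x-y)\ \text{ for all }x,y,\qquad
\varphi(X)-\psi(Y)={\sf c}(X-Y)\ \text{ a.s.}
\end{equation}
They can be chosen so that $\varphi(x)=\inf_y[\psi(y)+{\sf c}(x-y)]$ and $\psi(y)=\sup_x[\varphi(x)-{\sf c}(x-y)]$. In particular they are Lipschitz. By Rademacher's theorem, almost surely $\varphi$ is differentiable at $X$ and $\psi$ is differentiable at $Y$.

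The cost does not change when both points are translated by the same vector. By \eqref{dual}, the function $w\mapsto\varphi(X+w)-\psi(Y+w)$ is thus maximal at $w=0$. It follows that $\nabla\varphi(X)=\nabla\psi(Y)=:\xi$. It also follows that $g(w)=\E[\varphi(X+w)-\psi(Y+w)]$ is maximal at $0$. Now
\[
\nabla g(w)=\int\nabla\varphi(x)\,p(x-w)\rd x-\int\nabla\psi(y)\,\wt p(y-w)\rd y .
\]
Since $\nabla\varphi,\nabla\psi$ are bounded and $p,\wt p\in W^{1,1}$, the function $g$ is $C^2$, and
\begin{equation}\label{lap}
0\le-\Delta g(0)=\int\nabla\varphi\cdot\nabla p-\int\nabla\psi\cdot\nabla\wt p
=\E\Big[\xi\cdot\Big(\frac{\nabla p}{p}(X)-\frac{\nabla\wt p}{\wt p}(Y)\Big)\Big].
\end{equation}

To identify $\xi$, put $u=X-Y$. By \eqref{dual} and convexity, for $0<t\le1$,
\[
\varphi(X+tw)-\varphi(X)\le{\sf c}(u+tw)-{\sf c}(u)\le t\,[{\sf c}(u+w)-{\sf c}(u)].
\]
Hence $\xi\cdot w\le{\sf c}(u+w)-{\sf c}(u)$ for all $w$. The choice $w=\pm e^{(0)}$ gives $\xi\cdot e^{(0)}=0$. By \eqref{steps}, we then have $\xi\cdot w=\theta\cdot Dw$ for all $w$, where $\theta_k=\xi\cdot e^{(k)}$. The choice $w=te^{(k)}$ gives $t\theta_k\le(Du_k+t)_+-(Du_k)_+$ for all real $t$, which says that $\theta$ is adapted to $u$. So \eqref{lap} is the required inequality.
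\end{proof}

\subsection{Monotonicity of the interaction}

\begin{lemma}\label{lem:mono}
If $x,y\in\Xi^{(n)}$ and $\theta$ is adapted to $x-y$, then $\theta\cdot D\big(\nabla H_0(x)-\nabla H_0(y)\big)\ge0$.
\end{lemma}

\begin{proof}
With $u=x-y$ we have $\nabla H_0(x)-\nabla H_0(y)=\mathcal Lu$, where $\mathcal L$ is the linear map
\[
(\mathcal Lw)_i=\sum_{j\ne i}B_{ij}(w_i-w_j),\qquad B_{ij}=\frac{\beta}{(x_i-x_j)(y_i-y_j)} .
\]
The coefficients $B_{ij}$ are positive, and they decrease as $i$ moves away from $j$. Fix $1\le k<n$ and let $f=\mathcal Le^{(k)}$, so that
\[
f_i=-\sum_{j>k}B_{ij}\quad(i\le k),\qquad f_i=\sum_{j\le k}B_{ij}\quad(i>k).
\]
Thus $f$ is negative and decreasing on $\llbracket1,k\rrbracket$, and positive and decreasing on $\llbracket k+1,n\rrbracket$. In particular $Df_i\le0$ for $i\ne k$, and $\sum_iDf_i=f_n-f_1>0$.

If $Du_k>0$, then $\theta_k=1$ and $\theta\cdot Df\ge\sum_iDf_i>0$. If $Du_k<0$, then $\theta_k=0$ and $\theta\cdot Df\le0$. In all cases $Du_k\,(\theta\cdot D\mathcal Le^{(k)})\ge0$. Sum over $k$, and use \eqref{steps} and $\mathcal Le^{(0)}=0$.
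\end{proof}

\subsection{Proof of Proposition \ref{prop:comp}}

By Jensen's inequality, replacing $a$ and $b$ by $\E[a\mid X]$ and $\E[b\mid Y]$ does not increase the right side of \eqref{comp}. We may therefore assume that $a$ is a function of $X$ and $b$ is a function of $Y$. Take the coupling and the vector $\theta$ of Lemma \ref{lem:ot}. By \eqref{score} and Lemma \ref{lem:mono},
\[
\E\big[\theta\cdot(Db-Da)\big]\ge\E\big[\theta\cdot D\big(\nabla H_0(X)-\nabla H_0(Y)\big)\big]\ge0 .
\]
Since $\theta$ is adapted to $X-Y$, it follows that
\begin{align*}
\sum_k\kappa_k\,\E(DX_k-DY_k)_+&=\E\sum_k\theta_k\kappa_k(DX_k-DY_k)\\
&\le\E\sum_k\theta_k\big[(\kappa_kDX_k-Da_k)+(Db_k-\kappa_kDY_k)\big].
\end{align*}
As $0\le\theta_k\le1$, this implies \eqref{comp}.\qed

\end{document}
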